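\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\R}{\mathsf R}
\newcommand{\Hy}{\mathbf H}
\newcommand{\ep}{\varepsilon}
\renewcommand{\phi}{\varphi}

\title[M\"obius circles and hyperbolic rank rigidity]{M\"obius circles and hyperbolic rank rigidity\\ for CAT$(-1)$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study proper, geodesically complete CAT$(-1)$ spaces whose isometry group is cocompact and fixes no point at infinity. We prove that the boundary of such a space is connected by M\"obius circles if and only if the space is a rank-one symmetric space or is locally a hyperbolic building. This extends Hamenst\"adt's hyperbolic rank rigidity theorem from Riemannian manifolds to singular spaces. It also characterizes the boundaries of rank-one symmetric spaces with no hypothesis of homogeneity or smoothness: they are the only boundaries in this class that are topological manifolds connected by M\"obius circles.
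\end{abstract}

\maketitle

\section{Introduction}

The boundary at infinity of a rank-one symmetric space of non-compact type carries a canonical M\"obius structure, and a basic problem is to recognize these structures from their metric properties. Some known solutions begin with a large supply of symmetries. Buyalo and Schroeder \cite{BS14} assume the existence of space inversions, and Freeman and Le Donne \cite{FLD} assume $2$-point M\"obius homogeneity. Others use incidence axioms strong enough to single out the real \cite{FS13} or the complex \cite{BS15} hyperbolic spaces.

One simple incidence property is common to all of these boundaries. They are \emph{connected by M\"obius circles}: any two points lie on a M\"obius copy of the round circle. For the boundary of a CAT$(-1)$ space, this says that every geodesic lies in a hyperbolic plane, a condition known as higher hyperbolic rank. Hamenst\"adt \cite{Ham91} proved that a closed Riemannian manifold with curvature at most $-1$ and higher hyperbolic rank is locally symmetric. For singular spaces, Freeman and Le Donne \cite[Corollary 1.5]{FLD} showed that a finite-dimensional boundary connected by M\"obius circles is bi-Lipschitz to a sub-Riemannian manifold, provided that it is M\"obius homogeneous. Without homogeneity there are further examples, namely the hyperbolic buildings.

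The corresponding problem for flat planes is rank rigidity for CAT$(0)$ spaces; see \cite{BB95,Sta} and the recent preprint \cite{RR26}. There the Tits boundary is a central tool, whereas the Tits boundary of a CAT$(-1)$ space is discrete. In this paper we solve the hyperbolic problem.

\subsection{Results}

Rank-one symmetric spaces are of non-compact type and are scaled to have maximal sectional curvature $-1$. A \emph{local hyperbolic building} of dimension $n\geq2$ is a space in which every point has a neighborhood isometric to a ball about the tip of the hyperbolic cone over an $(n-1)$-dimensional spherical building. We do not require spherical buildings to be thick.

\begin{theorem}\label{T:main}
Let $X$ be a proper, geodesically complete {\rm CAT}$(-1)$ space with more than one point. Suppose its isometry group acts cocompactly and fixes no point of $\partial X$. Then $\partial X$ is connected by M\"obius circles if and only if $X$ is a rank-one symmetric space or a local hyperbolic building.
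\end{theorem}

\begin{corollary}\label{C:main}
For $X$ as in Theorem~\ref{T:main}, the following are equivalent.
\begin{enumerate}
\item $X$ is a rank-one symmetric space.
\item $\partial X$ is connected by M\"obius circles and is a topological manifold.
\item $\partial X$ is connected by M\"obius circles and $X$ is a topological manifold.
\end{enumerate}
\end{corollary}

The assumption on the group holds whenever $X$ is not a line and admits a cocompact discrete group of isometries. Thus Hamenst\"adt's theorem holds for closed topological manifolds with a locally CAT$(-1)$ metric. Some assumption of this kind is needed. If $Y$ is any Hadamard surface of curvature at most $-1$, then every geodesic of the warped product $\R\times_{\cosh}Y$ lies in a hyperbolic plane. Our results belong to the M\"obius category, and we make no claim about the bi-Lipschitz conjecture in \cite{FLD}.

\subsubsection{The two cases}
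To each $\omega\in\partial X$ we attach a CAT$(0)$ space $N_\omega$, which records the part of a horosphere that is contracted at the slowest possible rate. For a symmetric space it is the abelianization of the corresponding Heisenberg group. The main implication of Theorem~\ref{T:main} follows from the next two theorems. In both, $X$ is as above and $\partial X$ is connected by M\"obius circles.

\begin{theorem}\label{T:building}
If some $N_\omega$ is not a Euclidean space, then $X$ is a local hyperbolic building.
\end{theorem}

\begin{theorem}\label{T:flat}
If every $N_\omega$ is a Euclidean space, then $\partial X$ is $2$-point M\"obius homogeneous.
\end{theorem}

The plan for Theorem~\ref{T:flat} goes back to Hamenst\"adt: find a horizontal distribution on the boundary, and then a transitive group preserving it. Her argument uses the smoothness of the distribution, while ours is at first only continuous. We gain regularity by comparing the visual distance with the angle in a Euclidean blow-up of $X$. The key inequality, Lemma~\ref{L:twist}, plays the role of O'Neill's formula. It leads to a curvature tensor on the boundary, and to a differential equation that determines all cross-ratios.

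Several first-order tools are adapted from earlier work. The relation between distance functions and Busemann functions in Ptolemy spaces comes from \cite{FS13,BS14}. The space $N_\omega$ is a rescaled version of the space of strong asymptote classes in \cite{Lee00}, and Lemma~\ref{L:N}(2) is an analogue of Ballmann's angle lemma \cite{Bal95}.

\subsubsection{Structure of the paper}
Section~\ref{S:charts} develops first-order calculus along circles. Section~\ref{S:building} proves Theorem~\ref{T:building}. Section~\ref{S:regularity} constructs the curvature tensor. Section~\ref{S:homogeneity} proves Theorem~\ref{T:flat}, Theorem~\ref{T:main}, and Corollary~\ref{C:main}.

\subsection{Terminology}

We use standard comparison geometry from \cite{BH99}, and we pass to subsequences without comment. Until Section~\ref{s:end}, $X$ is as in Theorem~\ref{T:main}, $\Gamma$ is its isometry group, and $Z=\partial X$ is connected by M\"obius circles. Distances in $X$ are written $|pq|$, and $\Hy^n$ is real hyperbolic space.

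\subsubsection{Circles and lines}
For $p\in X$, let $d=d_p$ be the Bourdon distance on $Z$. It satisfies $\sin(\angle_p(x,y)/2)\leq d(x,y)\leq1$, and $d(x,y)=1$ exactly when $p$ lies on the geodesic $[x,y]$. We equip $Z_\omega=Z\setminus\{\omega\}$ with
\[i_\omega(y,z)=\frac{d(y,z)}{d(y,\omega)\,d(z,\omega)}.\]
This is a distance satisfying Ptolemy's inequality \cite{FS11}. Changing $p$ multiplies it by a constant.

A \emph{plane} is an isometric copy of $\Hy^2$ in $X$, and a \emph{circle} is a M\"obius circle in $Z$. By \cite{Bou96}, every M\"obius embedding into $Z$ of the boundary of a rank-one symmetric space extends to an isometric embedding into $X$. In particular, the circles are the boundaries of planes. The circles through $\omega$ are the closures of the \emph{lines} in $Z_\omega$, that is, of the isometric copies of $\R$ \cite[Lemma 3.2]{FLD}. By Ptolemy's inequality, $i_\omega(\cdot,z)$ is convex along every line. Two points of a circle are joined in it by an arc whose length is at most a universal multiple of their distance \cite[Proposition 3.3]{FLD}.

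\subsubsection{Blow-ups}
We need the following results of Lytchak and Nagano \cite[Theorems 1.1--1.3, Section 5, and Lemma 11.5]{LN19}.

\begin{fact}\label{F:LN}
A proper, geodesically complete {\rm CAT}$(0)$ space is locally doubling, and its topological and Hausdorff dimensions agree. Small balls about $q$ have the dimension of the tangent cone $T_q$. An open set of dimension $n$ contains a point with tangent cone $\R^n$. If uniformly locally doubling spaces of this kind converge and $q_j\to q$, then for each small $r$ the balls $B(q_j;r)$ eventually have dimension $\dim T_q$.
\end{fact}

A \emph{blow-up} at $p$ is a pointed limit $T=\lim(\lambda_jX,p_j)$ with $p_j\to p$ and $\lambda_j\to\infty$. Blow-ups are uniformly doubling, geodesically complete CAT$(0)$ spaces. By cocompactness and a diagonal argument, pointed limits of rescaled blow-ups are blow-ups. We give $\partial T$ the angle metric. Taking limits of the rays $[p_j,x]$ defines a surjection $\log:Z\to\partial T$ with
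\begin{equation}\label{E:log}
\angle(\log x,\log y)\leq\angle_p(x,y)\leq2\arcsin d_p(x,y).
\end{equation}
Thus $\partial T$ is compact, its metric induces the cone topology, and the blow-down of $T$ is the Euclidean cone $\Cone(\partial T)$. If $T_pX$ is Euclidean, then \eqref{E:log} shows that antipodes in $\partial T$ are unique, so $T$ is Euclidean. In a Euclidean cone we write $\langle q,u\rangle=|q||u|\cos\angle(q,u)$.

\subsubsection{Foldings}
A $1$-Lipschitz map $g$ to $\R^n$ or $\Hy^n$ is a \emph{folding} if, for every point $q$, each geodesic line through $g(q)$ is the isometric image of a line through $q$. We call such a line a \emph{lift}. Limits of foldings are foldings. A folding between Euclidean spaces is an orthogonal projection followed by an isometry. A \emph{coordinate} of a map $g$ to $\R^n$ is a function $\langle g,e\rangle+\mathrm{const}$ with $|e|=1$.

\section{Lines and Charts}\label{S:charts}

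\subsection{The space $N_\omega$}
Let $\hgt=e^{-b}$, where $b$ is the Busemann function of $\omega$ that vanishes at $p$. For $a,a'\in X$, define $\sigma(a,a')\geq0$ by
\[2\hgt(a)\hgt(a')\cosh|aa'|=\sigma(a,a')^2+\hgt(a)^2+\hgt(a')^2.\]
In the upper half-plane, $\sigma$ is the horizontal distance. By comparison for ideal triangles, $\sigma$ does not increase when $a$ or $a'$ moves toward $\omega$. It tends to $i_\omega(y,z)$ when $a\to y$ and $a'\to z$.

For $a\in X\cup Z_\omega$, let $a_t$ be the point of height $t$ on $[a,\omega]$, and put
\[\delta(a,a')=\inf_t\sigma(a_t,a'_t)=\lim_{t\to\infty}t\,|a_ta'_t|.\]
This is a pseudo-distance, and it is upper semicontinuous in $\omega$. Let $N_\omega$ be the associated complete metric space, with projection $\pi=\pi_\omega:X\cup Z_\omega\to N_\omega$. The map $\pi$ is $1$-Lipschitz on $Z_\omega$ and isometric on lines. By geodesic completeness, $\pi(Z_\omega)=\pi(X)$.

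\begin{lemma}\label{L:N}
Let $y\in Z_\omega$ and $t_j\to\infty$.
\begin{enumerate}
\item $N_\omega$ is a convex subset of the blow-up $T=\lim(t_jX,y_{t_j})$, and $\pi$ induces a $1$-Lipschitz retraction $T\to N_\omega$.
\item The angle between two half-planes bounded by $[\omega,y]$ is constant along $[\omega,y]$. It equals the angle at $\pi(y)$ between the corresponding rays of $N_\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $a\mapsto\lim a_{t_j}$ embeds $N_\omega$ isometrically in $T$. Since $\delta\leq\sigma$, the maps $\pi$ converge to a $1$-Lipschitz retraction. Such a retract is convex.

If $\alpha(t)$ is the angle at height $t$ between the half-planes over the rays $\ell,\ell'$, then $2\sin(\alpha(t)/2)=\lim_{s\to0}\sigma(\ell(s)_t,\ell'(s)_t)/s$. So $\alpha$ does not increase toward $\omega$, and it is at least the angle in $N_\omega$. Exchanging $\omega$ and $y$ shows that $\alpha$ is constant. Upper semicontinuity of angles under the convergence to $T$ gives the reverse inequality.
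\end{proof}

\subsection{Generic points}
Call $\omega$ \emph{generic} if a ray to $\omega$ accumulates, modulo $\Gamma$, on every parametrized geodesic. Our assumptions on $\Gamma$ make the geodesic flow topologically transitive modulo $\Gamma$ \cite[Chapter III]{Bal95}. Hence generic points are dense.

\begin{lemma}\label{L:generic}
There is $k\geq1$ with the following property. For generic $\omega$, the space $N_\omega$ embeds in a Euclidean space. The directions of the images of lines form the unit sphere of a $k$-dimensional subspace, and each is realized by a line through any given point of $Z_\omega$.
\end{lemma}

\begin{proof}
A ray to $\omega$ accumulates on a point with Euclidean tangent cone. So we may take $T=\R^m$ in Lemma~\ref{L:N}.

The set of planes containing a geodesic depends upper semicontinuously on the geodesic. By Fort's theorem \cite{For51}, it is continuous at some geodesic. Let $\ell$ be a line with $\ell(0)=y$, and let $y'\in Z_\omega$. Choose $R_j\to\infty$ such that translates of $[\omega,y]$, based at $y_{R_j}$, converge to that geodesic. The same translates of $[\omega,y']$ have the same limit. We therefore find lines $\ell_j$ with $\ell_j(0)=y'$ and $i_\omega(\ell_j(R_j),\ell(R_j))=o(R_j)$. Their limit is a line through $y'$ with the direction of $\ell$.

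The set of directions is thus closed and symmetric. It remains to show that it contains the bisector $e$ of any two of its elements $e_1,e_2$ at an angle $\alpha<\pi$. The map $\Pi=(\pi,\hgt)$ from $X$ to the upper half-space $\Hy^{m+1}$ is $1$-Lipschitz. From any $a\in X$, follow horocycles of length $s$ in planes with directions $e_1$ and $e_2$. By Lemma~\ref{L:N}(2), the distance between their endpoints agrees up to $o(s)$ with the distance between the images. So their midpoint $a'$ satisfies $|aa'|\leq s\cos(\alpha/2)+o(s)$, and $\Pi(a')$ is within $o(s)$ of the midpoint of the images. Iterating and passing to a limit, we obtain a unit-speed curve through $a$ that lifts the horocycle with direction $e$.

The rays from this curve to $\omega$ define a $1$-Lipschitz section of $\Pi$ over a horoball of $\Hy^2$, which must be isometric. Letting $a\to y$ along $[\omega,y]$ produces a line through $y$ with direction $e$.

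Finally, Lemma~\ref{L:N}(2), applied to the geodesic between two generic points, shows that $k$ does not depend on $\omega$.
\end{proof}

\subsection{Admissible circles}
A circle is \emph{admissible} if it is a limit of circles containing a generic point. Any two points lie on an admissible circle. Using short arcs of such circles, we obtain the following principle:
\begin{itemize}
\item[$(\ast)$] A locally Lipschitz map on an open subset of $Z$ that has zero speed almost everywhere along all admissible circles is locally constant. In particular, its image is countable.
\end{itemize}

For generic $\omega$, compose $\pi_\omega$ with the orthogonal projection to the subspace of Lemma~\ref{L:generic}, and with an isometry onto $\R^k$. A \emph{chart} at an arbitrary $\omega\in Z$ is a limit of such maps along generic points $\omega_j\to\omega$. A chart $\phi$ is a folding $Z_\omega\to\R^k$ with admissible lifts through all points in all directions; we use only these lifts. By the semicontinuity of $\delta$, it factors through a folding of $N_\omega$. Hence
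\[\Pi_\phi=(\phi\circ\pi,\hgt):X\to\Hy^{k+1}\]
is a folding. Limits of charts are charts.

Let $\gamma$ parametrize a circle by $d$-arclength, with $\gamma(0)=x$. View the circle as a line $\ell$ in $Z_x$ whose positive end corresponds to small $t>0$. Put
\[\beta_\gamma(z)=\lim_{R\to+\infty}\bigl(R-i_x(z,\ell(R))\bigr).\]
Since $\gamma(t)=\ell(R)$ with $tR\to1$ as $t\downarrow0$, we have
\begin{equation}\label{E:dual}
\frac{d}{dt}\Big|_{0^+}\ln\frac{d(\gamma(t),z)}{d(\gamma(t),z')}=\beta_\gamma(z')-\beta_\gamma(z).
\end{equation}
We call $x$ a \emph{smooth} point of the circle if reversing $\gamma$ changes $\beta_\gamma$ to $-\beta_\gamma$. In that case $\beta_\gamma$ is both concave and convex, hence affine, along every line of $Z_x$. It is also the only $1$-Lipschitz function $f$ with $f(\ell(R))=R$.

In the parameter of a line, the quotient in \eqref{E:dual} is a quotient of convex functions. So all but countably many points of a circle are smooth. Moreover, $\beta_\gamma$ is always the limit, up to constants, of the corresponding functions at smooth points $\gamma(t)$ with $t\downarrow0$.

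\begin{proposition}\label{P:charts}
Let $\gamma$ parametrize an admissible circle $C$, with $\gamma(0)=x$.
\begin{enumerate}
\item The function $\beta_\gamma$ is a coordinate of some chart at $x$.
\item If $x$ is smooth and $\phi$ is any chart at $\omega\neq x$, then $(\phi\circ\gamma)'(0)$ exists, and its length is the $i_\omega$-speed of $\gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Suppose first that $x$ is smooth and that $C$ contains a generic point $\omega\neq x$. Take generic $x_j\to x$, and lines in $Z_\omega$ through $x_j$ with the direction of $C$. They converge to a circle $C'$ through $\omega$ and $x$, which is a lift for some chart $\phi$ at $x$.

As $C$ and $C'$ have the same image in $N_\omega$, a half of $C$ and a half of $C'$ form a line in $Z_\omega$, and hence also a line in $Z_x$. Since $\beta_\gamma$ is affine on lines, it has unit slope along $C'$. By uniqueness, $-\beta_\gamma$ is a Busemann function of the line $\pi_x(C)$ in the CAT$(0)$ space $N_x$, and $\beta_\gamma$ is the opposite one. It follows that $\pi_x(C')=\pi_x(C)$. Thus a coordinate of $\phi$ has unit slope along $C$, and so it equals $\beta_\gamma$.

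For a smooth point of any admissible circle, take a limit of charts and use uniqueness again. For other points, take a limit along the circle.

(2) Take generic $\omega_j\to\omega$ that define $\phi$. By (1), there are lines in $Z_x$ through $\omega_j$ along which $\beta_\gamma$ has unit slope. These circles converge to a $\phi$-lift $\ell'$ in $Z_\omega$ with $\ell'(0)=x$ and some direction $e$. Reparametrize $\gamma$ by $i_\omega$-arclength. Formula \eqref{E:dual} with $z'=\omega$ gives, for a suitable orientation of $\ell'$,
\[i_\omega(\gamma(t),\ell'(\pm1))=1\mp t+o(t).\]
Since $\phi$ is $1$-Lipschitz, this forces $\phi(\gamma(t))=\phi(x)+te+o(t)$.
\end{proof}

We note two consequences. By (1), $\beta_\gamma$ is $1$-Lipschitz for $\delta$, so $-\beta_\gamma$ is always the Busemann function of the ray $\pi_x\circ\ell$. By (2) and $(\ast)$, if $N_\omega$ is Euclidean, then every chart at $\omega$ is an isometry $N_\omega\to\R^k$.

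\subsection{Circles seen from a blow-up}
Fix a blow-up $T$ at $p$.

\begin{lemma}\label{L:tangent}
Let $\gamma$ parametrize an admissible circle with $\gamma(0)=x$, and suppose $\angle(\log x,\log y)=\pi$. There is an admissible circle through $x$ and $y$ along which $\beta_\gamma$ has unit slope. If $\gamma'$ parametrizes any such circle from $x$, with the matching orientation, then $\log\gamma'$ runs from $\log x$ to $\log y$ along a geodesic at speed $2$, and
\[\angle(\log\gamma(t),\log\gamma'(t))=o(t)\quad\text{as }t\downarrow0.\]
\end{lemma}

\begin{proof}
Existence follows from Proposition~\ref{P:charts}(1). By \eqref{E:log}, $p\in[x,y]$. So the arc of $\gamma'$ from $x$ to $y$ has length $\pi/2$, and its image must be a geodesic. Let $z$ be an interior point of this arc. Since $d(\gamma(t),y)=1-O(t^2)$, formula \eqref{E:dual} gives $d(\gamma(t),z)=d(\gamma'(t),z)+o(t)$. Hence $\log\gamma(t)$ approaches $\log z$ at rate $2$, while its speed is at most $2$. The CAT$(1)$ inequality gives the conclusion.
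\end{proof}

If $T$ is Euclidean, we call an admissible circle \emph{round} when $\log$ maps it bijectively, at speed $2$, onto a great circle.

\begin{proposition}\label{P:round}
If $T=\R^n$, there is a continuous $k$-plane field $E$ on $S^{n-1}$, with $E(-u)=E(u)$, such that:
\begin{enumerate}
\item the one-sided tangents of the images of admissible circles lie in $E$;
\item for every $x\in Z$, each great circle tangent to $E$ at $\log x$ is the image of a round circle through $x$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $T=\lim(\lambda_jX,p_j)$, fix $x$, and choose $y_j$ with $p_j\in[x,y_j]$. For a chart $\phi$ at $x$, the rescalings of $\Pi_\phi$ converge to an affine folding $\R^n\to\R^{k+1}$. So the planes bounded by the lifts through $y_j$ converge to the $2$-planes spanned by $\log x$ and the unit vectors of a $k$-plane $E(x,\phi)\perp\log x$. This identifies $\R^k$ with $E(x,\phi)$ by a linear isometry. The lifts themselves converge to round circles.

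Let $\psi$ be another chart at $x$, and take $\psi$-lifts $\ell_j$ through $y_j$ with a fixed direction. At a smooth point of $\ell_j$ very close to $y_j$, continue $\ell_j$ by the $\phi$-lift with direction $(\phi\circ\ell_j)'$. By Proposition~\ref{P:charts}(2), the resulting curve has angle $\pi$ in $N_x$ at the junction, so it is a line. Its horocycles at the height of $p_j$ converge to a straight line in $T$. Thus $E(x,\psi)=E(x,\phi)=:E(x)$.

By Lemma~\ref{L:tangent}, $E(x)$ is spanned by the one-sided tangents at $x$. If $\log y=-\log x$, the same lemma gives $E(x)\subset E(y)$, and hence equality. So $E(x)$ depends only on $\pm\log x$. Continuity holds because limits of round circles are round.
\end{proof}

\section{Branching and Buildings}\label{S:building}

\subsection{Foldings that preserve dimension}
We use Lytchak's criterion \cite[Proposition 4.5]{Lyt05}: a finite-dimensional, geodesically complete CAT$(1)$ space is a spherical building if the set of antipodes of each point is discrete.

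\begin{lemma}\label{L:fold}
Let $Y$ be a proper, geodesically complete {\rm CAT}$(0)$ space with $\dim Y\leq n$.
\begin{enumerate}
\item If $g$ is a folding of $Y$ to $\R^n$ or $\Hy^n$ and $q\in Y$, then $g$ preserves the distance from $q$ to all nearby points.
\item Suppose $Y$ is a Euclidean cone and that, for each unit vector $u$, the function $\langle\cdot,u\rangle$ is a coordinate of a folding to $\R^n$. Then the link of $Y$ is a spherical building of dimension $n-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\bar g:T_qY\to\R^n$ be a limit of rescalings of $g$, with $\bar g(0)=0$. The function $\nu=|\cdot|^2-|\bar g|^2$ is non-negative. It is affine along lifts, and therefore constant along them. If $\nu$ took a value $\nu_0>0$, the image of the locally Lipschitz map $(\bar g,\nu)$ would contain $\R^n\times[0,\nu_0]$. This contradicts Fact~\ref{F:LN}.

So $\nu=0$ for every such limit, and $q$ is isolated in its fiber. For $q'$ near $q$, the lift from $q'$ of the segment $[g(q'),g(q)]$ must then end at $q$.

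(2) The antipodes of $u$ lie in a single fiber of the given folding, and this fiber is discrete by (1).
\end{proof}

\subsection{Walls}

\begin{lemma}\label{L:three}
If $N=N_\omega$ is not Euclidean, then some blow-up has the form $\R^m\times\Cone(Y)$, where $Y$ has at least three components.
\end{lemma}

\begin{proof}
Let $N\subset T$ be as in Lemma~\ref{L:N}, and let $K=\Cone(\partial N)\subset\bar T$ be the blow-downs. Each chart $\phi$ at $\omega$ blows down to a folding $\bar\phi:K\to\R^k$ that fixes the origin. Let $D\subset\partial N$ be the closure of the set of endpoints of images of admissible lines.

\emph{Step 1.} We claim that, for every chart $\phi$,
\begin{equation}\label{E:D}
\Cone(D)=\{q\in K:|\bar\phi(q)|=|q|\}.
\end{equation}
The right side is closed and contains the rays to endpoints of lifts. By Proposition~\ref{P:charts}(2), the image of an admissible line can be prolonged geodesically by a lift from any smooth point. Letting that point go to infinity proves one inclusion. Conversely, let $|\bar\phi(q)|=|q|>0$. Take lifts with direction $\bar\phi(q)$ from points approximating $q$. Their limit prolongs $[0,q]$ to a geodesic ray, which must be radial. So their endpoints converge to $q/|q|$.

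\emph{Step 2.} We show that $D$ is a building. For $u\in D$, Proposition~\ref{P:charts}(1) and compactness give a chart $\psi_u$ whose first coordinate is minus the Busemann function of $u$. The first coordinate of $\bar\psi_u$ is then $\langle\cdot,u\rangle$.

By \eqref{E:D}, $\bar\psi_u$ preserves the distance from any point of the ray $\R_+u$ to any point of $\Cone(D)$. So it is isometric on the sector spanned by $u$ and any $u'\in D$ with $\angle(u,u')<\pi$. By \eqref{E:D} again, $\Cone(D)$ is convex. Since $|\cdot|^2-|\bar\psi_u|^2$ is constant along lifts, lifts that meet $\Cone(D)$ stay in it. Hence $\Cone(D)$ is geodesically complete, and $\bar\psi_u$ restricts to a folding of it.

If the tangent cone of $\Cone(D)$ at $u$ is Euclidean, then $\bar\psi_u$ blows up there to a norm-preserving linear map. So $\dim\Cone(D)=k$, and Lemma~\ref{L:fold}(2) applies.

\emph{Step 3.} Suppose $D$ were a round sphere. For $u\in D$, the $\psi_u$-lifts of the first coordinate direction would all join $u$ to its unique antipode in $D$. Then $N=\R^k\times N'$ with $D=\partial\R^k$, and every chart is the projection to $\R^k$. By Proposition~\ref{P:charts}(2) and $(\ast)$, $N'$ is a point, contrary to our assumption. Thus some panel of $D$ lies in at least three chambers. At a point over its interior, $\Cone(D)$ has tangent cone $\R^{k-1}\times V$, where $V$ is a union of at least three rays with a common origin.

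\emph{Step 4.} Let $P:K\to\Cone(D)$ be the nearest-point projection. Then $\langle Pq,u\rangle\geq\langle q,u\rangle$ for $u\in D$. A $\bar\psi_u$-lift through $q$ joins $u$ to an antipode $u'$, which lies in $D$ by \eqref{E:D}. Therefore
\[0=\langle q,u\rangle+\langle q,u'\rangle\leq\langle Pq,u\rangle+\langle Pq,u'\rangle\leq0,\]
and $\langle Pq,u\rangle=\langle q,u\rangle$.

Compose $P$ with the retraction $\bar T\to K$. Limits of horocycles provide $\bar\psi_u$-lifts through all points of $\bar T$. So every geodesic ray of $\Cone(D)$ lifts from every point above its initial point. Blowing up over the panel and projecting, we find a blow-up $T'$ and a $1$-Lipschitz map $\rho:T'\to V$ with the same lifting property.

Among all such pairs $(T',\rho)$, choose one for which $T'$ has a Euclidean factor $\R^m$ of maximal dimension. Passing to the tangent cone at a point of $\rho^{-1}(0)$, we may assume $T'=\R^m\times\Cone(Y)$. A point of $\rho^{-1}(0)$ outside $\R^m$ would have a tangent cone with a larger Euclidean factor. So $\rho^{-1}(0)\subset\R^m$. The three rays of $V$ lift to pairwise opposite rays, so $Y\neq\varnothing$. The preimages of the open rays of $V$ now partition $T'\setminus\R^m$ into at least three non-empty open sets.
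\end{proof}

\begin{lemma}\label{L:wall}
Suppose $\R^m\times\Cone(Y)$ is a blow-up and $Y$ is disconnected. Then $Y$ is finite. If it has at least three points, then $m=k$.
\end{lemma}

\begin{proof}
The boundary of this blow-up is the join $S^{m-1}*Y$. On the open set where $\log x\notin S^{m-1}$, let $\zeta(x)\in Y$ be the $Y$-component of $\log x$. The point $\log x$ has an antipode whose $Y$-component lies in another component of $Y$. Every geodesic to this antipode starts out with constant $Y$-component. By Lemma~\ref{L:tangent} and $(\ast)$, the surjection $\zeta$ has countable image. So the compact CAT$(1)$ space $Y$ is finite.

Now let $1,2,3\in Y$. The boundary is a union of hemispheres with a common equator. The tangent cone at a point of the $i$-th open half-space is a Euclidean blow-up. Its map $\log_i:Z\to S^m$ sends the $i$-th hemisphere to the north and all others to the south. Let $E_i$ be the corresponding plane field, and let $\mathfrak r$ be the reflection in the equator.

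Over the third hemisphere, $\log_1=\log_2$. So $E_1=E_2$ on the south, and then everywhere by antipodal symmetry and continuity. Over the first hemisphere, $\log_2=\mathfrak r\circ\log_1$. Hence $E=E_1$ is invariant under $\mathfrak r$.

Let $e$ be the north pole and $P=E(e)\subset\R^m$. Take a great circle tangent to $E$ at a point $v$ of the open northern hemisphere. It crosses the equator transversally at some $u$. Since $E(u)$ is $\mathfrak r$-invariant, it contains $e$. So the great circle through $u$ and $e$ is tangent to $E$, and $u\in P$. We conclude that $E(v)\subset\R v+P$.

Consequently, the projection of $v/\langle v,e\rangle$ to the orthogonal complement of $P$ in $\R^m$ has zero derivative along $E$. By $(\ast)$ it takes countably many values. Thus $P=\R^m$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:building}}

\begin{proof}
Put $n=k+1$.

\emph{Step 1: $\dim X=n$.} Call a point \emph{low} if it has a neighborhood of dimension at most $n$, and \emph{high} otherwise. By Lemmas~\ref{L:three} and~\ref{L:wall} and Fact~\ref{F:LN}, $X$ has low points. Suppose it also has high points. At a high point nearest to some low point, the tangent cone has points of both kinds, again by Fact~\ref{F:LN}.

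Among blow-ups $\R^m\times\Cone(Y)$ with points of both kinds, take $m$ maximal. If $Y$ were connected, we could repeat the construction away from $\R^m$ and increase $m$. So $Y$ is finite by Lemma~\ref{L:wall}. Then the local dimension is constant, a contradiction.

\emph{Step 2: links.} Let $u$ belong to the space of directions $\Sigma_q$, and let $\phi$ be a chart at the end of a ray with direction $u$. Blowing up $\Pi_\phi$ gives a folding $T_qX\to\R^n$ with $\langle\cdot,u\rangle$ as a coordinate. By Lemma~\ref{L:fold}(2), $\Sigma_q$ is a spherical building of dimension $n-1$.

\emph{Step 3: half-planes.} Let $q\in[x,y]$, and let $u\in\Sigma_q$ point toward $x$. We claim that every direction $w$ of $\Sigma_q$ at $u$ is tangent to a half-plane bounded by $[x,y]$.

By compactness we may assume that $w$ points into an open chamber. Take $u'$ in this chamber, on the geodesic with direction $w$. Along a geodesic through $q$ with direction $u'$, the lifts of a chart give a distance non-decreasing map from $S^{k-1}$ to the round $(k-1)$-sphere of directions at $u'$. Such a map is onto. So some admissible plane through $q$ is tangent to the segment $[u',u]$. Its boundary contains a point $x'$ in the direction $u$. Apply Lemma~\ref{L:tangent} in $T_qX$, first to $(x',y)$ and then to $(y,x)$. This gives the required half-plane.

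\emph{Step 4: geodesics from $p$ do not branch near $p$.} Fix $p\in X$ and a folding $\Pi_\phi$. Work in a small closed ball about $p$ on which $\Pi_\phi$ preserves the distance from $p$, and put $f=\cosh|p\,\cdot|$. By Lemma~\ref{L:fold}(1),
\begin{equation}\label{E:cosh}
f''=f\quad\text{on an initial part of every geodesic segment in the ball.}
\end{equation}
For $q\neq p$, let $v_q\in\Sigma_q$ point toward $p$, and let $\alpha(q)$ be the diameter of its set of antipodes. The function $\alpha$ is upper semicontinuous. It tends to $0$ as $q\to p$, because radial rays in $T_pX$ do not branch. We claim that $\alpha=0$ on a small punctured ball.

Suppose $\alpha(q)>0$. Write $\Sigma_q$ as the join of a round sphere and a thick building $B$ without spherical factor \cite[Section 3.7]{KL97}, and write $v_q=(u\cos\vartheta,b\sin\vartheta)$. In an apartment of $B$, some wall has distance at least $\arcsin n^{-1/2}$ from $b$, as one sees by averaging over the roots. The other half-apartments along that wall contain antipodes of $b$ at twice this distance from each other. So $\vartheta<\pi/2$ if the ball is small.

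Let $b_1,b_2$ be antipodes of $b$ at maximal distance $\alpha_0$. Then $\sin(\alpha(q)/2)=\sin\vartheta\sin(\alpha_0/2)$. By Step 3, a geodesic through $q$ with direction $u$ bounds half-planes $H_1,H_2$ tangent to $b_1,b_2$. Complete $H_i$ to an abstract copy of $\Hy^2$. In the other half, place a point $\tilde p$ at distance $|pq|$ from $q$ and at angle $\vartheta$ from $u$.

On $H_i$, the functions $f$ and $f_0=\cosh|\tilde p\,\cdot|$ agree to first order at $q$. Since $f''\geq f$ along geodesics, $f\geq f_0$ on $H_i$. By \eqref{E:cosh}, $f(q')=f_0(q')$ for $q'$ near $q$ in the direction $u$. So the direction in $H_i$ at $q'$ that points away from $\tilde p$ is an antipode of $v_{q'}$. The half-planes still meet at angle $\alpha_0$ at $q'$, by Lemma~\ref{L:N}(2). The law of sines now shows that
\[\lambda(q):=\sinh|pq|\,\sin(\alpha(q)/2)\]
satisfies $\lambda(q')\geq\lambda(q)$, while $|pq'|<|pq|$. But $\{\lambda\geq\lambda(q)\}$ is a compact set not containing $p$. Applying the argument at its point nearest to $p$ gives a contradiction.

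\emph{Step 5.} By Step 4, each $v_q$ lies in the spherical factor of $\Sigma_q$. So $f$ is differentiable along geodesics near $p$, and \eqref{E:cosh} holds along entire segments. By the equality case of the CAT$(-1)$ inequality, all small triangles with vertex $p$ are hyperbolic. Thus a ball about $p$ is a ball in the hyperbolic cone over $\Sigma_p$.
\end{proof}

\section{Regularity and Curvature}\label{S:regularity}

In this section and in Section~\ref{s:dev}, every $N_\omega$ is Euclidean. Let $E_x$ be the space $N_x$ with origin $\pi_x(p)$. Charts are isometries, and limits of charts are charts. So the $E_x$ form a continuous Euclidean vector bundle, and $\pi_x(y)$ is continuous in $(x,y)$.

By Proposition~\ref{P:charts}(1), all points of admissible circles are smooth. We define the velocity $\dot\gamma\in E_x$ of a unit-speed circle by $\beta_\gamma=\langle\dot\gamma,\pi_x\rangle+\mathrm{const}$. By Lemma~\ref{L:N}(2), there is a linear isometry $O_{yx}:E_x\to E_y$ that takes the velocity at $x$ of each admissible circle through $x$ and $y$ to its velocity at $y$. Both $\dot\gamma$ and $O$ are continuous, and $O_{xy}=O_{yx}^{-1}$. Formula \eqref{E:dual} and the proof of Proposition~\ref{P:charts}(2) give
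\begin{equation}\label{E:calc}
\frac d{dt}\ln d(\gamma,y)=-\langle\dot\gamma,\pi_\gamma(y)\rangle,\qquad
\frac d{dt}\pi_y(\gamma)=-\frac{O_{y\gamma}\dot\gamma}{d(\gamma,y)^2}.
\end{equation}

Our goal is to differentiate $O$. Below, $r$ and $s$ are small. Implicit constants, and the constant $M$, depend only on $X$ and may change from line to line. We write $O^*(r^m)$ for a quantity that is $O(r^{m'})$ for every $m'<m$.

\begin{lemma}\label{L:killing}
If a map $G:\overline{B(0;r)}\subset\R^k\to\R^k$ satisfies $|\langle G(a)-G(a'),a-a'\rangle|\leq\eta r$ for all $a,a'$, then $G$ is within $O(\eta)$ of an affine map.
\end{lemma}

\begin{proof}
Assume $G(0)=0$. The matrix $\langle G(re_i),e_j\rangle$ is skew up to $O(\eta)$. After subtracting a skew linear map, $G(re_i)=O(\eta)$. Then $r\langle G(a),e_i\rangle=\langle G(a),a\rangle-\langle G(a),a-re_i\rangle=O(\eta r)$.
\end{proof}

\subsection{Estimates in a Euclidean blow-up}
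Fix a Euclidean blow-up at $p$, with its plane field $E$. We consider pairs $(x,y)$ for which
\[u=\log x\quad\text{and}\quad v=-\log y\]
are close. The derivatives of $u$ and $v$, divided by $2$, identify $E_x$ with $E(u)$ and $E_y$ with $E(v)$. Then $O=O_{yx}$ is an isometry $E(u)\to E(v)$. By Lemma~\ref{L:tangent}, it is the identity when $u=v$. Put
\[c=-4\ln d(x,y),\qquad c_0=-4\ln\cos\tfrac12\angle(u,v),\qquad h=c_0-c.\]
By \eqref{E:log}, both $c$ and $h$ lie between $0$ and $c_0=\frac12|u-v|^2+O(|u-v|^4)$.

Let $x(t)$ and $y(t')$ be round circles, parametrized by angle. By \eqref{E:calc}, for $Z$ and for the round sphere,
\begin{equation}\label{E:mixed}
c_{tt'}=-e^{c/2}\langle O\dot u,\dot v\rangle,\qquad
h_{tt'}=e^{c/2}\langle O\dot u,\dot v\rangle-e^{c_0/2}\langle O_0\dot u,\dot v\rangle,
\end{equation}
where $O_0$ is spherical parallel transport from $u$ to $v$. Ptolemy's inequality shows that $f(t)=d(x(t),y)$ satisfies $f''+f/4\geq0$ weakly. As $f\leq1$, this also gives $f^2+4f'^2\leq1$. Hence
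\begin{equation}\label{E:convex}
c_{tt}\leq1+c_t^2/4,\qquad c_t^2\lesssim c,\qquad h_{tt}\gtrsim-|u-v|^2,
\end{equation}
and the same holds in $t'$.

Let $\varrho$ be the length distance on the sphere defined by curves tangent to $E$, and let $P_u$ be the orthogonal projection to $E(u)$. Define
\[\tau(r)=\sup\|P_u-P_v\|,\qquad\theta(r)=\sup|P_v(Ow-w)|,\qquad\ep(r)=r+\theta(r)^{1/2}.\]
The suprema are over all Euclidean blow-ups, all pairs with $\varrho(u,v)<r$, and all unit $w\in E(u)$. Since $|Ow-w|^2=2\langle Ow-w,Ow\rangle\leq2\theta$, we have $\tau\lesssim\ep$.

Moreover, $\ep(r)\to0$ as $r\to0$. Indeed, modulo $\Gamma$, any sequence of Euclidean blow-ups subconverges to one, and round circles converge to round circles. If $|u_j-v_j|\to0$, then $u=v$ in the limit, where $O$ is the identity.

\begin{lemma}\label{L:quadratic}
Put $\Theta=\tau(Mr)^2+\theta(Mr)^2+r^2$. Then $h\lesssim r^2\Theta$ whenever $\varrho(u,v)<r$, and $\theta(r)\lesssim\Theta$.
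\end{lemma}

\begin{proof}
Let $\varrho(u,v)<r$ and $\tau'=\tau(Mr)+r$. The vector $v-u$ is within $r\tau'$ of $E(u)$. So there are round circles with $x(0)=x$ and $y(a)=y$, for some $0\leq a\leq r$, such that $|u(t)-v(t)|\lesssim r\tau'$ and $|\dot u(t)-\dot v(t')|\lesssim\tau'$ for $t,t'\in[0,a]$. Then $|O\dot u-\dot v|\lesssim\tau'+\theta(Mr)$, and \eqref{E:mixed} gives $|h_{tt'}|\lesssim\Theta$. Therefore
\[h(0,a)\leq h(0,a)+h(a,0)\leq c_0(0,0)+c_0(a,a)+O(r^2\Theta)\lesssim r^2\Theta.\]
This is the first claim. After enlarging $M$, it holds on larger balls. By \eqref{E:convex}, the first derivatives of $h$ in $x$ and in $y$ are then $O(r\Theta)$.

Fix unit vectors $w\in E(u)$ and $w'\in E(v)$. Let $y(t')$ be a round circle from $y$ with velocity $w'$. Let $x(t)$ now be an admissible \emph{line in $Z_y$} from $x$, affinely parametrized, with initial velocity $w$. Put
\[\Phi(t)=c(x(t),y)-c(x(t),y(r)),\qquad|t|\leq r.\]
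The function $e^{\Phi/4}$ is a multiple of $i_y(x(t),y(r))$, so it is convex. Hence $\Phi''\gtrsim-r^2$. The bounds on $h$ and Taylor's formula for $c_0$ give
\[\Phi(t)=-r\,c_{t'}(x(t),y)-r^2/2+O(r^2\Theta).\]
By \eqref{E:calc}, $c_{t'}(x(t),y)$ is exactly affine in $t$, with slope $-e^{c(x,y)/2}\langle Ow,w'\rangle$. Semiconvexity then yields $\Phi'(0)=r\langle Ow,w'\rangle+O(r\Theta)$. On the other hand, differentiating $c=c_0-h$ directly yields $\Phi'(0)=r\langle w,w'\rangle+O(r\Theta)$.
\end{proof}

\begin{lemma}\label{L:twist}
Let $\varrho(u,v)<s$, and let $w\in E(u)$ be a unit vector. Take round circles from $x$ and $y$ with velocities $w$ and $Ow$. Then
\begin{enumerate}
\item $|O\dot u(t)-\dot v(t')|\lesssim\ep(Ms)^2$ for $|t|,|t'|\leq s$;
\item $|Ow-w|\lesssim|u-v|/s+\ep(Ms)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\ep=\ep(Ms)$, $\kappa=|Ow-w|$, and $\rho=|u-v|$. We have
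\[\dot u(t)-\dot v(t')=(w-Ow)-tu+t'v+O(s^2).\]
The vector $w-Ow$ has length $O(\ep)$, and its projection to $E(v)$ is $O(\ep^2)$. So its projection to $E(v(t'))$ is $O(\ep^2)$. The projections of $u$ and $v$ to $E(v(t'))$ are $O(s)$. Now (1) follows from the definition of $\theta$.

By (1), $\langle O\dot u,\dot v\rangle=1-O(\ep^4)$. By Lemma~\ref{L:quadratic}, $h=O(\ep^4)$. So \eqref{E:mixed} gives
\[h_{tt'}\geq\tfrac12|O_0\dot u-\dot v|^2-O(\ep^4).\]
Since $|v(t')-u(t')|\leq\rho+s\kappa$, we have $O_0\dot u(t)=\dot u(t')+O(\rho+s\kappa)$. Hence $|O_0\dot u-\dot v|\geq\kappa-M(\rho+s\kappa)$. On the other hand, $0\leq h\leq c_0$ gives
\[\iint_{[-s,s]^2}h_{tt'}\leq c_0(s,s)+c_0(-s,-s)\leq(1+Ms^2)(\rho+s\kappa)^2.\]
Combining these bounds, we get
\[\sqrt2\,s\bigl(\kappa-M(\rho+s\kappa)\bigr)\leq(1+Ms^2)(\rho+s\kappa)+Ms\ep^2.\]
Since $\sqrt2>1$ and $s$ is small, (2) follows.
\end{proof}

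\begin{proposition}\label{P:decay}
We have $\ep(r)=O^*(r)$.
\end{proposition}

\begin{proof}
Fix $u_0$. Use the coordinates $u/\langle u,u_0\rangle=u_0+a+z$, with $a\in E(u_0)$ and $z\perp E(u_0)$. The field $E$ is given by $dz=A(u)\,da$. Great circles tangent to $E$ become straight lines, so $A(u)e$ is constant along the one with $\dot a=e$. Within $\varrho$-distance $O(r)$ of $u_0$, we have $|A|\lesssim\ep(Mr)$ and $|z|\lesssim r\,\ep(Mr)$.

Let $\lambda$ be small, and apply Lemma~\ref{L:twist}(2) with $s=r/\lambda$. It shows that, at two such points with the same coordinate $a$, the values of $A$ differ by $O(\eta)$, where
\[\eta=\lambda\,\ep(Mr)+\ep(Mr/\lambda)^2.\]
Thus, up to $O(\eta)$, each row of $A$ is a function of $a$ satisfying the hypothesis of Lemma~\ref{L:killing}. So $A$ is within $O(\eta)$ of a linear function of $a$. Restricting to $|a|\lesssim\lambda r$, we obtain $\tau(\lambda r)\lesssim\eta$.

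Together with Lemma~\ref{L:quadratic}, this gives, for all small $\mu$,
\[\ep(\mu r)\leq M\mu\,\ep(r)+M\ep(r/\mu)^2,\]
where $M$ does not depend on $\mu$. If $r_0$ is small in terms of $\mu$, induction yields $\ep(\mu^jr_0)\leq(2M\mu)^{j-1}\ep(r_0)$. Since $\mu$ is arbitrarily small, the proposition follows.
\end{proof}

\subsection{The curvature tensor}
Fix $p\in[x_0,y_0]$. Identify $E_{y_0}$ with $E_{x_0}$ by $O$. For $x\in Z_{y_0}$ and $y\in Z_{x_0}$ with $x\neq y$, put
\[a=\pi_{y_0}(x),\quad b=\pi_{x_0}(y),\quad|x|=i_{y_0}(x,x_0),\quad|y|=i_{x_0}(y,y_0),\]
\[L(x,y)=\ln\frac{d(x,y)\,d(x_0,y_0)}{d(x,y_0)\,d(x_0,y)},\qquad U(x,y)=O_{x_0y}O_{yx}O_{xy_0}O_{y_0x_0}.\]
We write $\nabla_a$ and $\nabla_b$ for gradients along admissible circles with respect to these coordinates. By \eqref{E:calc}, the field $F=\nabla_aL$ satisfies
\begin{equation}\label{E:F}
\nabla_bF=e^{-2L}U^{-1},\qquad F(x,y_0)=0,\qquad F(x_0,y)=b.
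\end{equation}
Moving $p$ along $[x_0,y_0]$ multiplies $|x|$ and $|y|$ by reciprocal factors.

For each $p\in[x_0,y_0]$ there is a Euclidean blow-up at $p$ with $\log x_0=-\log y_0$. To find one, blow up $T_pX$ at a non-zero point of the given line, so that the line splits off, and then blow up at a Euclidean point. Choose $p$ so that $|x|=|y|=r$. The four maps in $U$ are within $O^*(r^2)$ of orthogonal projections between planes at distance $O^*(r)$. Hence
\begin{equation}\label{E:U}
U(x,y)-I=O^*(|x||y|).
\end{equation}
By changing the base pair, we also see that when $|x|,|y|\lesssim r$, moving $x$ or $y$ by a distance $\rho\lesssim r$ changes $U$ by $O^*(r\rho)$.

\begin{proposition}\label{P:R}
There are bilinear maps $\mathcal R_x:E_x\times E_x\to\operatorname{End}(E_x)$, for $x\in Z$, such that, for every base pair and for small $|x||y|$,
\begin{equation}\label{E:R}
U(x,y)=I+\mathcal R_{x_0}(a,b)+O\bigl((|x||y|)^{17/16}\bigr).
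\end{equation}
For each $y_0$, the tensor $(O_{y_0x})_*\mathcal R_x$ does not depend on $x$.
\end{proposition}

\begin{proof}
In Steps 1--3, all points satisfy $|x|,|y|\lesssim r$.

\emph{Step 1.} Suppose $a(x_1)=a(x_2)$ and $b(y_1)=b(y_2)$. We claim that
\begin{equation}\label{E:fiber}
\sum_{i,j}(-1)^{i+j}F(x_i,y_j)=O^*(r^{10/3}).
\end{equation}
Let $\lambda\in\{1,2\}$. Choose $p'\in[x_1,y_1]$ so that replacing $p$ by $p'$ divides $i_{y_0}$ by $\lambda$. Take a Euclidean blow-up at $p'$ with $u_1=v_1$. Along a short arc from $x_1$ to $x_2$, the unit velocity $\dot u$ is a fixed linear function of $\dot a$, up to $O^*(r)$. Since $\int\dot a=0$, we get $u_2-u_1=O^*(r^2)$. The same holds for $v_2-v_1$. So $c(x_i,y_j)=O^*(r^4)$.

For one of the four pairs, take round circles as in Lemma~\ref{L:twist}, with $s=r^{2/3}$. Put $g(t)=c(x(t),y(t))$. For $|t|\leq s$ we have $|u(t)-v(t)|=O^*(s^2)$. So \eqref{E:mixed}, \eqref{E:convex}, and Lemma~\ref{L:twist}(1) give, weakly,
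\[g''\leq\tfrac14(c_t^2+c_{t'}^2)+|O\dot u-\dot v|^2=O^*(s^4).\]
Since $g\geq0$, it follows that $|g'(0)|\leq g(0)/s+O^*(s^5)=O^*(r^{10/3})$.

This holds for every direction $w$. Both gradients of $c$ are $O^*(r^2)$ by \eqref{E:convex}. Passing to the coordinates $a,b$ involves relative errors $O^*(r^2)$, so
\[\lambda\nabla_ac+\lambda^{-1}\nabla_bc=O^*(r^{10/3})\quad\text{at each }(x_i,y_j).\]
Now $c+4L$ is a function of $x$ plus a function of $y$. The alternating sum of $\lambda\nabla_aL+\lambda^{-1}\nabla_bL$ is therefore $O^*(r^{10/3})$. Using both values of $\lambda$ proves \eqref{E:fiber}.

\emph{Step 2.} Suppose $b(y_1)=b(y_2)$, and let $G=F(\cdot,y_2)-F(\cdot,y_1)$. We claim that $G$ is an affine function of $a$, up to $O^*(r^{10/3})$.

By Step 1, $G$ is a function of $a$ up to this error. By \eqref{E:F} and \eqref{E:U}, $G=O^*(r^3)$. The function $\exp(L(\cdot,y_2)-L(\cdot,y_1))$ is convex along lines in $Z_{y_1}$. Along such a line, $\dot a=e+O^*(r^2)$ for a constant unit vector $e$. So $\langle G,e\rangle$ is non-decreasing along it, up to $O^*(r^5)$. A segment of the line reaches any prescribed value of $a$ up to $O^*(r^3)$, and correcting the endpoint changes $G$ by $O^*(r^5)$. Lines in $Z_{y_2}$ give the opposite monotonicity. Lemma~\ref{L:killing} proves the claim.

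\emph{Step 3.} Put $x^0=x_0$, and choose $x^1,\dots,x^k$ with $a(x^i)=re_i$. Given $x$, write $a(x)=\sum t_i\,a(x^i)$ with $\sum t_i=1$, and put
\[W(y)=F(x,y)-\sum t_iF(x^i,y).\]
By Step 2, $W$ is a function of $b$ up to $O^*(r^{10/3})$. Since $L=\langle a,b\rangle+O^*(r^4)$, formula \eqref{E:F} gives
\[\nabla_bW=U(x,y)^{-1}-\sum t_iU(x^i,y)^{-1}+O^*(r^4).\]
By \eqref{E:U}, this matrix is skew up to $O^*(r^4)$. So Lemma~\ref{L:killing} shows that $W$ is affine in $b$, up to $O^*(r^{10/3})$.

Along a line of length $r^{7/6}$, the matrix $\nabla_bW$ varies by $O^*(r^{13/6})$. Taking difference quotients at this scale, we see that it is constant up to $O^*(r^{13/6})$. It vanishes at $y_0$. Thus $U-I$ is linear in $a$, up to $O^*(r^{13/6})$. By symmetry the same holds in $b$, so $U-I$ is bilinear in $(a,b)$ up to $O(r^{17/8})$.

\emph{Step 4.} By moving $p$, we get a bilinear approximation on each box $\{|x|\leq r_1,\,|y|\leq r_2\}$ with small $r_1r_2$, with error $O((r_1r_2)^{17/16})$. Halving $r_1$ or $r_2$ changes the bilinear map by $O((r_1r_2)^{1/16})$. Summing geometric series gives \eqref{E:R}, with a tensor that might depend on $y_0$.

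Replacing $y_0$ by $y_1$ replaces $U(x,y)$ by $U(x,y)U(x,y_1)^{-1}$ and $b$ by $b-b(y_1)$. Letting $x\to x_0$, we see that the tensor on $E_{x_0}$ does not depend on $y_0$. Exchanging the roles of the two points shows that its transport to $E_{y_0}$ does not depend on $x_0$.
\end{proof}

\section{M\"obius Homogeneity}\label{S:homogeneity}

\subsection{Developments and the proof of Theorem~\ref{T:flat}}\label{s:dev}
By Proposition~\ref{P:R}, all the tensors $\mathcal R_x$ are isometric to one tensor $\mathcal R$ on $\R^k$. A \emph{marking} consists of a pair $(x_0,y_0)$, a point $p\in[x_0,y_0]$, and an isometry $E_{x_0}\to\R^k$ taking $\mathcal R_{x_0}$ to $\mathcal R$. It determines the distance $i_{x_0}$ and the chart $b$. Moving $y_0$, with $p$ on a fixed horosphere about $x_0$, gives another marking with the same distance and a translated chart.

A \emph{path} is a curve $\gamma$ in $Z_{x_0}$ with a piecewise continuous velocity, bounded away from zero, such that the second formula in \eqref{E:calc} holds for every $y$ off the curve. Its \emph{development} is $b\circ\gamma$. Arcs of admissible circles are paths. Every regular piecewise $C^1$ curve in $\R^k$ is the development of a path from any point over its initial point. Indeed, we may lift inscribed polygons and pass to the limit in the integrated form of \eqref{E:calc}.

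\begin{lemma}\label{L:ode}
Let $y(t)$ be a path from $y_0$. Let $x(s)$ be a segment of an admissible line in $Z_{y_0}$ that starts at $x_0$ and is disjoint from the path. Then
\[e^{L(x(s),y(t))}=\frac{i_{x_0}(x(s),y(t))}{i_{x_0}(x(s),y_0)}\]
depends only on the curves $a(s)$ and $b(t)$, and not on the marking or on the choice of lifts.
\end{lemma}

\begin{proof}
For the base pair $(x(s),y_0)$, the coordinate of $y$ is $F(x(s),y)$. So Proposition~\ref{P:R} and \eqref{E:F} give
\[\partial_sL=\langle\dot a,F\rangle,\qquad\partial_sU=U\,\mathcal R(\dot a,F),\qquad F(s,t)=\int_0^te^{-2L}U^{-1}\dot b\,dt,\]
with $L=0$ and $U=I$ at $s=0$. This is a differential equation in $s$ for a pair of continuous functions of $t$. Its right side is locally Lipschitz, so the solution is unique.
\end{proof}

\begin{lemma}\label{L:closed}
A path is determined by its initial point and its development. If one path with a given development is closed, then so is every path with that development, in every marking.
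\end{lemma}

\begin{proof}
Suppose first that the development starts at $0$ and lies in a half-space $\{\langle\cdot,e\rangle\leq0\}$. Let $x(s)$ run from $x_0$ toward $y_0$ along a lift of the ray $\R_+e$. Lemma~\ref{L:ode} shows, in the limit, that the distance between the endpoints of the path depends only on the development.

Apply this to a short arc followed by its reverse, based at an endpoint of the arc. One path with this development is closed, so all are. This gives local uniqueness, and hence the first claim.

For the second claim, start a closed path at a point where $\langle b,e\rangle$ is maximal. All paths with the resulting development are closed. By uniqueness, the same holds for the original starting point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:flat}]
Choose markings for two pairs $(x_0,y_0)$ and $(x_0',y_0')$. By Lemma~\ref{L:closed}, there is a bijection $\Psi:Z_{x_0}\to Z_{x_0'}$ with $\Psi(y_0)=y_0'$ that takes paths to paths with the same development. We show that $\Psi$ preserves the distance between any two points $y$ and $z$.

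Let $Q$ be the union of the admissible lines through $z$, a closed set. The claim is clear if $y\in Q$. Otherwise, take an admissible circle through $y$ and a point of $Q\setminus\{z\}$. It cannot contain both $z$ and $x_0$, so one of its arcs between these two points avoids both. Let $y_1$ be the first point of $Q$ on this arc, starting from $y$.

Move the base point of the first marking to $y_1$, and that of the second to $\Psi(y_1)$. Let $x(s)$ run from $x_0$ to $z$ along the line through $y_1$ and $z$, on the side opposite to $y_1$. It is disjoint from the arc between $y_1$ and $y$, and the same is true of their images under $\Psi$. By Lemma~\ref{L:ode}, $\Psi$ preserves $i_{x_0}(z,y)/i_{x_0}(z,y_1)$. It preserves the denominator, because $y_1\in Q$.

So $\Psi$ is an isometry. It extends to a M\"obius self-homeomorphism of $Z$ taking $(x_0,y_0)$ to $(x_0',y_0')$.
\end{proof}

\subsection{Proofs of Theorem~\ref{T:main} and Corollary~\ref{C:main}}\label{s:end}

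\begin{proof}[Proof of Theorem~\ref{T:main}]
Suppose $Z$ is connected by M\"obius circles and $X$ is not a local hyperbolic building. By Theorems~\ref{T:building} and~\ref{T:flat}, $Z$ is $2$-point M\"obius homogeneous. The space $Z_\omega$ is proper, unbounded, and connected. By \cite[Theorem 1.2]{FLD}, such a space is isometric to an $\alpha$-snowflake of the punctured boundary of a rank-one symmetric space $S$. Since $Z_\omega$ contains a line, $\alpha=1$.

Thus $Z$ is M\"obius equivalent to $\partial S$. By \cite{Bou96}, the equivalence extends to an isometric embedding $S\to X$. It is onto, because every point of $X$ lies on a complete geodesic.

Conversely, every geodesic of a rank-one symmetric space lies in a plane. In a CAT$(-1)$ local hyperbolic building of dimension $n$, every geodesic lies in an isometric copy of $\Hy^n$. This is the hyperbolic case of \cite[Proposition 1.3 and Theorem 1.4]{BL06}; see Remark 1.4 there.
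\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:main}]
Clearly (1) implies (2) and (3). Assume (2) or (3). By Theorem~\ref{T:main}, we may suppose that $X$ is a local hyperbolic building of dimension $n$. It then contains a copy $H$ of $\Hy^n$. Also $\dim Z\leq n-1$, since $Z$ is an inverse limit of metric spheres. By invariance of domain and connectedness, $\partial H=Z$ in case (2) and $H=X$ in case (3). In both cases $X=\Hy^n$.
\end{proof}

\end{document}
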